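# Wave tails and the classification of Darboux integrable equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A wave equation $u_{xy}=F(x,y,u,u_x,u_y)$ is Darboux integrable when it has a nontrivial conserved quantity on each family of characteristics. Goursat's classification problem asks for all such equations. The answer is classical for integrals of order at most two, while the lists proposed for higher orders have turned out to be incomplete. We solve the problem for all orders, locally and for holomorphic $F$. The tails left by pulses on a characteristic form a finite-dimensional Lie algebra, and two curves in this algebra determine the equation when both orders exceed one. We find all the algebras and curves that can occur. Apart from the cases with a first order integral or two second order ones, there are four infinite families and two isolated equations.

## 1. Introduction

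Very few wave equations can be solved in closed form, and the search for those that can goes back to Laplace. In two spacetime dimensions, with null coordinates $x$ and $y$, the main tool is Darboux's method [1]. It applies to an equation
$$u_{xy}=F(x,y,u,u_x,u_y) \tag{1.1}$$
if some expression $I$ in $u$ and its derivatives is constant along the lines $x=\text{const}$ on every solution, and another one, $J$, is constant along the lines $y=\text{const}$. For Liouville's equation $u_{xy}=e^u$, for example, $I=u_{xx}-\frac12u_x^2$. Goursat's classification problem [2] is to find all such equations, up to the exchange of $x$ and $y$ and the transformations
$$x\to X(x),\qquad y\to Y(y),\qquad u\to f(x,y,u). \tag{1.2}$$

Goursat settled the case of integrals of order at most two, and Vessiot [3] explained his list by means of Lie groups. Anderson, Fels and Vassiliou [4] later attached a group to Darboux integrable systems in general. Higher orders were studied by Gau, Gosse and Lainé [5], and Zhiber and Sokolov [6] presented a list intended to be complete. However, Kaptsov [7] observed that an equation of Lainé leaves the problem open, and Startsev [8] has very recently produced further equations.

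For linear equations the question can be phrased in terms of wave tails. Bombelli and Sonego [9] place a $\delta$-like pulse on a characteristic and examine what it leaves behind. They also show that the general solution is a sum of two progressing waves of finite order iff the Kundt–Newman sequence [10], i.e., the Laplace cascade, terminates at both ends. They do not treat nonlinear equations, but the cascade of the linearisation of (1.1) is known to terminate iff (1.1) is Darboux integrable [11]. Our construction can be interpreted in terms of the tails of this linearisation. The tails form a finite-dimensional space, on which the nonlinearity induces a Lie bracket.

Our result is the following. Let $m\ge n$ be the least orders of the two integrals. *Up to (1.2), the Darboux integrable equations are exactly those listed below.* The cases of low order are:

**(i)** $n=1$. The equation is $D_xJ=0$, where $J$ is defined by one of the relations
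$$u_y=\sum_i\beta_if_i(x),\qquad u_y=\beta_0u+\sum_i\beta_if_i(x),\qquad u_y=\beta_0+\beta_1u+\beta_2u^2, \tag{1.3}$$
with finitely many functions $\beta_i=\beta_i(y,J)$.

**(ii)** $m=n=2$. The equation is associated, as in section 4, with two curves in a three-dimensional Lie algebra. This is the case of Goursat and Vessiot.

For $m\ge3$ and $n\ge2$ there are only the following possibilities:

**(iii)** Linear equations, with any $m$ and $n$.

**(iv)** Equations of Moutard type, $u_{xy}=(\alpha e^{-u})_x-(\beta e^{u})_y$, with any $m$ and $n$.

**(v)** Equations of Goursat type, $u_{xy}=2\lambda\sqrt{u_xu_y}$, with $m=n$.

**(vi)** Equations for $u=Z/\psi^2$, where $\psi$ solves a linear equation and $\mathrm dZ$ is a quadratic conservation law of it. Here $m=n$ or $m=n+1$.

**(vii)** The two equations (7.7) and (7.9), with $m=n=3$.

The coefficients in (iii)–(vi) are functions of $x$ and $y$, constructed from two curves by the formulas of section 7. The main new statement is that the list is complete. We are not aware of an earlier description of family (vi) in arbitrary order. We claim no novelty for the individual equations in the other items; see [1,2,6,8].

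We begin in section 2 with some general facts about (1.1), and give definitions in section 3. Section 4 reduces the problem to one about Lie algebras, which is solved in sections 5 and 6. The equations are computed in section 7, and section 8 contains concluding remarks. All functions are holomorphic, and all Lie algebras are complex. We work near a generic point of the jet space and shrink domains whenever convenient. For $v$ in the Lie algebra $\mathfrak g$ of a group $G$, the corresponding left- and right-invariant vector fields are denoted by $v^L$ and $v^R$.

## 2. The two-dimensional equation

As coordinates on the jets of solutions of (1.1) we take $x$, $y$, $u=u_0$, and $u_j=\partial_x^ju$, $\bar u_j=\partial_y^ju$ for $j\ge1$. The total derivatives $D_x$ and $D_y$ commute. The function $D_x\bar u_j=D_y^{j-1}F$ depends only on $x,y,u,u_1,\bar u_1,\dots,\bar u_j$, and symmetrically for $D_yu_j$.

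If $D_yI=0$, then $I$ contains no $\bar u_j$, since the highest one would produce a term in $\bar u_{j+1}$. If it contains no $u_j$ with $j\ge1$ either, it is a function of $x$. Otherwise we call $I$ an *integral of order $m$*, where $u_m$ is its highest argument. Integrals $J$ with $D_xJ=0$ are defined in the same way.

Suppose that $I$ and $J$ are integrals of the least orders $m$ and $n$, and put
$$d:=m+n-1. \tag{2.1}$$
Let $\mathcal P$ be the manifold with coordinates $x,y,u,u_1,\dots,u_{m-1},\bar u_1,\dots,\bar u_{n-1}$. Its fibres over the $(x,y)$ plane have dimension $d$, and vectors tangent to them will be called *vertical*. For a constant $\iota$ we solve $I=\iota$ for $u_m$, and define on $\mathcal P$
$$X_\iota:=\partial_x+\sum_{j=0}^{m-1}u_{j+1}\,\partial_{u_j}+\sum_{j=1}^{n-1}(D_y^{j-1}F)\,\partial_{\bar u_j}. \tag{2.2}$$
The field $Y_\kappa$ is obtained symmetrically from $J=\kappa$. The equations $I=\iota$, $J=\kappa$ and their total derivatives cut out a copy of $\mathcal P$ in the jet space, to which $D_x$ and $D_y$ are tangent. Their restrictions are $X_\iota$ and $Y_\kappa$, so
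$$[X_\iota,Y_\kappa]=0\qquad\text{for all }\iota,\kappa. \tag{2.3}$$

A function on $\mathcal P$ annihilated by every $X_\iota$ is annihilated by $D_x$. Since $n$ is minimal,
$$X_\iota\Phi=0\ \text{ for all }\iota\quad\Longrightarrow\quad\Phi=\Phi(y), \tag{2.4}$$
and likewise for the $Y_\kappa$. Finally, if $m\ge2$, then $\partial_\iota X_\iota$ is a nonzero multiple of $\partial_{u_{m-1}}$, and
$$[X_\iota,\partial_{u_j}]\equiv-\partial_{u_{j-1}}\pmod{\partial_{u_{m-1}}},\qquad 2\le j\le m-1. \tag{2.5}$$

## 3. Definitions

The property that we want to characterise is:

> **DI$_{m,n}$:** Equation (1.1) is *Darboux integrable with orders $m,n$* iff it has integrals $I$ and $J$, and their least orders are $m$ and $n$.

By a *curve* in a $d$-dimensional vector space we shall always mean a function $a(x)$ whose values span the space. For generic $x$ the vectors $a,a',\dots,a^{(d-1)}$ are then a basis. We write
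$$\mathcal A_k(x):=\operatorname{span}\{a,a',\dots,a^{(k-1)}\} \tag{3.1}$$
for the osculating spaces, and $\mathcal B_k(y)$ for those of a second curve $b(y)$. They are unaffected by rescaling or reparametrising the curve. Two elementary facts will be used repeatedly.

**(a)** *A fixed subspace $K$ with $\dim K+k\le d$ meets $\mathcal A_k(x)$ only in zero, for generic $x$.* Indeed, $a$ projects to a curve in the quotient by $K$.

**(b)** *A nonzero skew form $\omega$ that vanishes on $\mathcal A_r(x)$ for all $x$ has rank at least $2r$.* To see this, let $s$ be the least value of $i+j$ for which $\omega(a^{(i)},a^{(j)})\not\equiv0$. Differentiating the relations with $i+j=s-1$ gives
$$\omega(a^{(i)},a^{(s-i)})=(-1)^i\,\omega(a,a^{(s)})\not\equiv0,\qquad 0\le i\le s.$$
Hence $s\ge2r-1$. The Gram matrix of $a,\dots,a^{(s)}$ is antitriangular and invertible, which proves the claim.

A curve in a Lie algebra $\mathfrak g$ has *depth $r$* if $\mathcal A_1(x),\dots,\mathcal A_r(x)$ are subalgebras for all $x$. We do not require $r$ to be maximal. The image of such a curve in a quotient algebra also has depth $r$.

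> **DC$_{m,n}$:** For $m,n\ge2$, equation (1.1) has the *double coset property* iff there are a Lie algebra $\mathfrak g$ of dimension $m+n-1$, curves $a(x)$ and $b(y)$ in it of depths $m-1$ and $n-1$, and a family of solutions $u=U(x,y,g)$, $g\in G$, such that
> $$\mathcal A_{m-1}(x)^L\,U=0,\qquad \mathcal B_{n-1}(y)^R\,U=0,\qquad \mathrm d_gU\ne0. \tag{3.2}$$

Thus $U$ labels the double cosets of $G$ with respect to two moving subgroups.

Most of the algebras that we shall meet have a bracket of the form
$$[v,w]=\chi(v)\,w-\chi(w)\,v+\omega(v,w)\,z, \tag{3.3}$$
where $z\neq0$ is a vector, $\chi$ is a linear form with $\chi(z)=0$, and $\omega$ is a skew form. Direct substitution shows that the Jacobi identity is equivalent to
$$\bigl(\chi-\omega(\,\cdot\,,z)\bigr)\wedge\omega=0. \tag{3.4}$$
We call the algebra *scalar* if $\omega=0$, and *quadratic* if $\omega\ne0$ and $\chi=\omega(\cdot,z)$. In a scalar algebra every subspace is a subalgebra. In a quadratic one, by (a), a curve has depth $r<d$ iff $\omega$ vanishes on $\mathcal A_r(x)$.

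Two algebras of dimension five will also appear. One is the *equiaffine algebra* $\mathfrak{sl}_2\ltimes\mathbb C^2$. The other is the *extended Engel algebra*, with basis $h,e_1,\dots,e_4$. Here the only nonzero brackets among the $e_i$ are $[e_1,e_2]=e_3$ and $[e_1,e_3]=e_4$, and $\operatorname{ad}h$ multiplies them by $1,1,2,3$, respectively.

## 4. Equivalence between DI and DC

We shall now show that *for $m,n\ge2$, DI$_{m,n}$ and DC$_{m,n}$ are equivalent, and every pair of curves of the required depths determines an equation.*

Assume DI$_{m,n}$, for the moment with any $m,n\ge1$. We first choose a convenient origin for the values of $I$. Let $\iota_0=\iota,\iota_1,\iota_2,\dots$ be independent variables, representing the derivatives of a function $\iota(x)$. For a vertical field $V$ depending on them, put
$$\nabla V:=[X_\iota,V]+\sum_k\iota_{k+1}\,\frac{\partial V}{\partial\iota_k}. \tag{4.1}$$
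Let $\mathcal W$ be the span, over meromorphic functions, of the fields $\nabla^k(\partial_\iota X_\iota)$. We claim that it has rank $d$; this is an instance of a known fact in control theory [12].

Take a basis $W_i$ of $\mathcal W$ in reduced echelon form, and suppose that $\iota_k$ is the highest of the new variables occurring in it. The coefficient of $\iota_{k+1}$ in $\nabla W_i$ is $\partial W_i/\partial\iota_k$, which must belong to $\mathcal W$. Its pivot components are zero, so it vanishes. Therefore $\mathcal W$ is independent of all the $\iota_k$, and is a distribution on $\mathcal P$. It contains the differences of the $X_\iota$ and is stable under brackets with each of them. If its rank were less than $d$, the $X_\iota$ would generate an involutive distribution of rank at most $d$ on a manifold of dimension $d+2$. By the Frobenius theorem this contradicts (2.4).

It follows that the fields $\nabla^k(\partial_\iota X_\iota)$ with $k<d$ are independent. Choose a function $\iota(x)$ on whose jet they remain so, and replace $I$ by $I-\iota(x)$. Then $V:=\partial_\iota X_\iota|_{\iota=0}$ and its first $d-1$ iterated brackets with $X_0$ form a vertical frame. We do the same for $J$, obtaining a field $\bar V$.

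By (2.3) there are coordinates in which $X_0=\partial_x$ and $Y_0=\partial_y$. These identify all the fibres with a single manifold. Again by (2.3), $V=V(x)$ is independent of $y$, $\bar V=\bar V(y)$ is independent of $x$, and $[V(x),\bar V(y)]=0$. The fields on the fibre that commute with the frame $\bar V^{(k)}(y_0)$ form a Lie algebra $\mathfrak g$, and each of them is determined by its value at one point. As $\mathfrak g$ contains the frame $V^{(k)}(x_0)$, it has dimension $d$. We may therefore identify the fibre with a local Lie group $G$, whose left-invariant fields are $\mathfrak g$. The fields commuting with these are the right-invariant ones, so that
$$V=a(x)^L,\quad \bar V=b(y)^R,\quad X_\iota=\partial_x+\alpha(x,\iota)^L,\quad Y_\kappa=\partial_y+\beta(y,\kappa)^R, \tag{4.2}$$
where $a$ and $b$ are curves in $\mathfrak g$. This recovers, for (1.1), the group of [3,4].

The algebra $\mathfrak g$ is an invariant of the equation. In fact, by (2.4) any other integrals of least order are functions of $(x,I)$ and of $(y,J)$, and by (4.2) they lead to the same invariant fields on a fibre.

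By (2.5), for $k\le m-1$ the distribution $\mathcal A_k^L$ is spanned by $\partial_{u_{m-1}},\dots,\partial_{u_{m-k}}$. It is involutive, so $a$ has depth $m-1$, and it annihilates $u$. The same holds for $b$. Hence the coordinate $u$ on $\mathcal P$, regarded as a function $U(x,y,g)$, satisfies (3.2). For each $g$ it is a solution of (1.1) with $I=J=0$. This proves DI $\Rightarrow$ DC.

For the converse, let $m,n\ge2$ and take any curves of depths $m-1$ and $n-1$ in an algebra of dimension $d$. By (a), at generic $(x,y)$,
$$\mathfrak g=\mathcal A_m\oplus\mathcal B_{n-1}=\mathcal A_{m-1}\oplus\mathcal B_n. \tag{4.3}$$
Near the identity, the distribution $\mathcal A_{m-1}^L+\mathcal B_{n-1}^R$ is thus involutive of corank one. A function $U$ satisfying (3.2) exists, and is unique up to $U\to f(x,y,U)$. Moreover $\rho:=(a^{(m-1)})^LU\ne0$. Differentiating (3.2) we find
$$(a^{(i)})^L\,\partial_x^jU=\begin{cases}0,&i+j<m-1,\\ (-1)^j\rho,&i+j=m-1,\end{cases} \tag{4.4}$$
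and every $\partial_x^jU$ is annihilated by $\mathcal B_{n-1}^R$. There are symmetric relations for $\partial_y^kU$. Together they show that $U$, the $\partial_x^jU$ with $1\le j<m$, and the $\partial_y^kU$ with $1\le k<n$ are coordinates on $G$.

The functions $U$, $U_x$, $U_y$ and $U_{xy}$ are all annihilated by $\mathcal A_{m-2}^L+\mathcal B_{n-2}^R$, which has corank three. The first three are independent, so $U_{xy}=F(x,y,U,U_x,U_y)$ for a unique $F$. This is the equation determined by the two curves.

Now let $\iota(x)$ and $\kappa(y)$ be arbitrary functions, and put
$$u=U\bigl(x,y,\eta(y)\,\xi(x)\bigr),\qquad \xi^{-1}\xi'=\iota\,a,\qquad \eta'\eta^{-1}=\kappa\,b. \tag{4.5}$$
By (4.4), $u_j=\partial_x^jU$ for $j<m$, $\bar u_k=\partial_y^kU$ for $k<n$, and $u_{xy}=U_{xy}$, with the right hand sides evaluated at $g=\eta\xi$. Hence (4.5) solves the equation, and $g$ is a function of its jet. In addition,
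$$(-1)^{m-1}\rho^{-1}\bigl(u_m-\partial_x^mU\bigr)=\iota(x). \tag{4.6}$$
This relation and its counterpart in $y$ show that the solutions (4.5) realise all jets. The left hand side of (4.6) is therefore an integral of order $m$.

An integral of lower order would be a function of $x,y,g$ annihilated by $\partial_y+\kappa\, b^R$ for all $\kappa$. It would be independent of $y$, and then of $g$, because $b$ spans $\mathfrak g$. So $m$ is the least order, and by symmetry so is $n$. This completes the proof that DC $\Rightarrow$ DI.

Let us interpret the construction in terms of waves. For infinitesimal $\iota$, (4.5) gives the perturbation $\bigl(\int^x\iota\,a\,\mathrm dx\bigr)^LU$. A pulse $\iota=\delta(x-x_0)$ leaves the tail $a(x_0)^LU$, so $\mathfrak g$ is the space of tails. If $\Lambda$ is the scalar operator of order $d$ that annihilates $a$, and $\iota=\Lambda^*R$, the integral can be done by parts and no tail remains. By (3.2) the result involves only $R,\dots,R^{(n-1)}$, and is a progressing wave in the sense of [9].

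If $m\ge n$, the depth $r=m-1$ satisfies $r<d\le2r+1$. It thus remains to prove the following statement, which occupies the next two sections.

*Let $2\le r<d\le2r+1$. A $d$-dimensional Lie algebra with a curve of depth $r$ is scalar or quadratic, or else $r=2$ and it is $\mathfrak{sl}_2$, the equiaffine algebra, or the extended Engel algebra.*

## 5. Curves in nonsolvable algebras

We first show that *the subalgebras $\mathcal A_k$, $k\le r$, are solvable.* Differentiation of sections defines a linear map $\mathcal A_k\to\mathfrak g/\mathcal A_k$ with kernel $\mathcal A_{k-1}$. By the Leibniz rule it is a 1-cocycle. Suppose that $\mathcal A_k$ contains a copy of $\mathfrak{sl}_2$. By Whitehead's lemma, the cocycle has on it the form $v\mapsto v\cdot\zeta$. The stabiliser of $\zeta$ has codimension at most one, so it contains a Borel subalgebra, and $\zeta$ is invariant. Our $\mathfrak{sl}_2$ therefore lies in $\mathcal A_{k-1}$. Descending to $\mathcal A_0=0$ gives a contradiction.

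Next we prove that *$\mathfrak g$ cannot be simple of rank $\ell\ge2$.* Suppose that it is. Let $\mathfrak b=\mathfrak t\oplus\mathfrak n$ be a Borel subalgebra, $B$ the corresponding group, and $N=\dim\mathfrak n$. Since $2N+\ell\le2r+1$,
$$r\ge N+1. \tag{5.1}$$
Each $\mathcal A_r(x)$ lies in a Borel subalgebra. The pairs formed by $x$ and such a subalgebra make up an analytic set that maps properly onto the domain of $x$. Near a generic point we can thus choose $c(x)\in G$ holomorphically, so that $\tilde{\mathcal A}_k:=\operatorname{Ad}_c^{-1}\mathcal A_k$ lies in $\mathfrak b$ for $k\le r$. With $A=c^{-1}c'$, differentiation becomes $\partial_x+\operatorname{ad}A$. Consequently
$$[A,\tilde{\mathcal A}_{r-1}]\subset\mathfrak b. \tag{5.2}$$
For generic $x$, $A$ lies in none of the finitely many proper parabolic subalgebras $\mathfrak p\supset\mathfrak b$. Otherwise $\operatorname{Ad}_c\mathfrak p$ would be constant and would contain the curve.

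Let $\mathcal O$ be the $B$-orbit of the class of $A$ in $\mathfrak g/\mathfrak b$. Through the Killing form, each positive root vector $e_\gamma$ defines a function $\phi_\gamma$ on $\mathcal O$. The elements of $\mathfrak n$ that vanish on $\mathcal O$ form an ideal $\mathfrak i$ of $\mathfrak b$. If $\mathfrak i$ contained a simple root vector, it would contain the nilradical of the corresponding maximal parabolic, and $A$ would lie in that parabolic.

Hence there is a point of $\mathcal O$ at which $\phi_\alpha\ne0$ for all simple roots $\alpha$. Its orbit under the maximal torus has dimension $\ell$, so $\dim\mathcal O\ge\ell$. The stabiliser of the class of $A$ then has dimension at most $N$, and by (5.2) it contains $\tilde{\mathcal A}_{r-1}$. Comparing with (5.1), we find that $r=N+1$, that $\tilde{\mathcal A}_{r-1}$ is the stabiliser, and that the torus orbit is dense in $\mathcal O$.

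If $\alpha,\beta$ are simple and $\alpha+\beta$ is a root, density gives $\phi_{\alpha+\beta}=C\phi_\alpha\phi_\beta$ with a constant $C$. The derivation induced by $e_\alpha$ annihilates $\phi_\alpha$ and sends $\phi_\beta$ to a nonzero multiple of $\phi_{\alpha+\beta}$. It acts nilpotently on $\phi_\beta$, so $C=0$. Thus $\mathfrak i\supset[\mathfrak n,\mathfrak n]$. Modulo $\mathfrak b$, $A$ is then a combination of all the negative simple root vectors with nonzero coefficients, and its stabiliser is $\mathfrak n$. It follows that $\tilde{\mathcal A}_r\supset\mathfrak n+[A,\mathfrak n]=\mathfrak b$. This contradicts $r=N+1$, as $\ell\ge2$.

Now let $\mathfrak g$ be any nonsolvable algebra satisfying our hypotheses, and $\mathfrak s$ a simple quotient. The previous argument applies to $\mathfrak s$ with depth $\min(r,\dim\mathfrak s-1)$, so $\mathfrak s=\mathfrak{sl}_2$. If $r\ge3$, the solvable algebra $\mathcal A_3$ would map onto $\mathfrak s$. Hence $r=2$ and $d\le5$.

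The algebra $\mathcal A_2$ maps isomorphically onto a moving Borel subalgebra $e(x)^\perp$ of $\mathfrak{sl}_2$, where $e(x)$ is nilpotent. The images of $a$ and $a'$ are orthogonal to $e$. The image of $a$ is therefore orthogonal to $e$ and $e'$, and so is proportional to $e$. It follows that $[a,a']$ is a nonzero multiple of $a$. As $a$ spans $\mathfrak g$, we have $\mathfrak g=[\mathfrak g,\mathfrak g]$. By the Levi decomposition, the only nonzero perfect algebras of dimension at most five are $\mathfrak{sl}_2$ and $\mathfrak{sl}_2\ltimes\mathbb C^2$. This settles the nonsolvable case.

## 6. Curves in solvable algebras

For solvable $\mathfrak g$ we argue by induction over $d$. By Lie's theorem there is a one-dimensional ideal $\mathbb Cz$. Let $\bar{\mathfrak g}$ be the quotient. If $d=3$, then $\bar{\mathfrak g}$ is scalar, like every two-dimensional algebra. If $d\ge4$, it has a curve of depth $r'=\min(r,d-2)\ge2$, and $\dim\bar{\mathfrak g}\le2r'$. By induction it is scalar or quadratic. In the second case, (b) forces $\dim\bar{\mathfrak g}=2r'$. Then $r'=r$, $d=2r+1$, and the skew form of $\bar{\mathfrak g}$ is nondegenerate.

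Suppose first that $\bar{\mathfrak g}$ is scalar. The bracket of $\mathfrak g$ then has the form (3.3). Since $z\notin\mathcal A_r$, the form $\omega$ vanishes on $\mathcal A_r$. Either $\omega=0$, or its rank is at least four by (b), and then (3.4) gives $\chi=\omega(\cdot,z)$. So $\mathfrak g$ is scalar or quadratic.

Suppose now that $\bar{\mathfrak g}$ is quadratic. Its form $\chi$ is nonzero, and we normalise $a$ so that $\chi(a)=1$. Then $[a,a']=a'$ holds in $\bar{\mathfrak g}$. It also holds in $\mathfrak g$, because the subalgebra $\mathcal A_2$ projects injectively. Solve $c'c^{-1}=-a'$ with $c(x_0)=1$. Differentiation shows that $\operatorname{Ad}_c^{-1}a$ is a constant $h$, so that
$$a=\operatorname{Ad}_ch,\qquad [h,c^{-1}c']=c^{-1}c'. \tag{6.1}$$
Let $\mathfrak n_1$ be the eigenspace of $\operatorname{ad}h$ with eigenvalue $1$. It generates a graded subalgebra $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2\oplus\cdots$, with $\operatorname{ad}h=j$ on $\mathfrak n_j$. By (6.1), $c(x)$ stays in $\exp\mathfrak n$, and the curve stays in $\mathbb Ch\oplus\mathfrak n$. This subalgebra is therefore the whole of $\mathfrak g$.

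In $\bar{\mathfrak g}$ the eigenvalues $1$ and $2$ of $\operatorname{ad}h$ have multiplicities $2r-2$ and $1$. The dimensions of the $\mathfrak n_j$ must thus be
$$(2r-1,\,1),\qquad(2r-2,\,2),\qquad\text{or}\qquad(2r-2,\,1,\,1). \tag{6.2}$$

In the first case, $\mathfrak n_2$ is a one-dimensional ideal with scalar quotient, a situation that we have already treated.

In the second case, the expression $[v,w]-\chi(v)w+\chi(w)v$ takes values in $\mathfrak n_2$. By (a) it vanishes on $\mathcal A_r$. Composing it with linear forms on $\mathfrak n_2$, we get a pencil of skew forms. Their Pfaffian on $\mathfrak n_1$ has a zero, so some nonzero member has rank at most $2r-4$ on $\mathfrak n_1$. That member is the orthogonal sum of this restriction and a form of rank two on $\mathbb Ch\oplus\mathfrak n_2$. Its rank is less than $2r$, contrary to (b).

In the third case, the bracket $\mathfrak n_1\times\mathfrak n_1\to\mathfrak n_2$ is given by a nondegenerate skew form $\sigma$, and the bracket $\mathfrak n_1\times\mathfrak n_2\to\mathfrak n_3$ by a nonzero linear form $\theta$. The Jacobi identity reads $\theta\wedge\sigma=0$, so $\sigma$ has rank two. Hence $r=2$ and $\mathfrak g$ is the extended Engel algebra. This completes the proof of the statement at the end of section 4.

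## 7. The list of equations

**First order integrals.** Let $n=1$. The distribution $\mathcal A_{m-1}(x)^L$ has corank one and is independent of $y$. After a change $u\to f(x,y,u)$, we may take $U$ independent of $y$. By (4.2), $u_y=\beta(y,J)^RU$. The right-invariant fields descend to a finite-dimensional Lie algebra of fields $Z(x,u)\,\partial_u$.

By Lie's classification [13], a change $u\to f(x,u)$ brings such an algebra, near a generic point, to one of three forms. These are the span of fields $f_i(x)\partial_u$; the span of such fields and $u\partial_u$; and the span of $\partial_u,u\partial_u,u^2\partial_u$. This gives (1.3).

Conversely, suppose that one of the relations (1.3) can be solved for $J$. On solutions of $D_xJ=0$, the $y$-derivative acts on $u,u_1,u_2,\dots$ as a prolonged element of the algebra. Any differential invariant of the algebra other than a function of $x$ is then an integral $I$. Such invariants exist because the algebra is finite-dimensional. This proves (i).

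**Two second order integrals.** Depth one is no restriction on a curve, so (ii) follows directly from section 4.

From now on $m\ge3$ and $m\ge n\ge2$. Then $d\ge4$, and $\mathfrak g$ is scalar, quadratic, equiaffine or extended Engel. In each case it is enough to exhibit a function $U$ satisfying (3.2).

**Scalar algebras.** Both curves are arbitrary. If $\chi=0$, then $G=\mathbb C^d$ and
$$U=\det\bigl(g,\,a,\dots,a^{(m-2)},\,b,\dots,b^{(n-2)}\bigr). \tag{7.1}$$
This is linear in $g$, so the equation is linear. We obtain (iii), in a form that goes back to Darboux [1].

If $\chi\ne0$, then $G$ is the group of dilations and translations of $\mathbb C^{d-1}$. The elements $a(x)$ and $b(y)$ generate dilations about points $c_1(x)$ and $c_2(y)$. Put $\Delta=g(c_1)-c_2$ and
$$\begin{aligned}
z_1&=\det\bigl(\Delta,\,c_1',\dots,c_1^{(m-2)},\,c_2',\dots,c_2^{(n-1)}\bigr),\\
z_2&=\det\bigl(\Delta,\,c_1',\dots,c_1^{(m-1)},\,c_2',\dots,c_2^{(n-2)}\bigr).
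\end{aligned} \tag{7.2}$$
The two subgroups rescale $\Delta$, or add to it the derivative vectors common to both determinants. Hence $U=\ln(z_1/z_2)$.

As linear forms in $\Delta$, $z_1$ and $z_2$ are a basis of the annihilator of those common vectors. The derivatives $\partial_yz_1$ and $\partial_xz_2$ are again given by forms in this annihilator. After multiplying $z_1$ and $z_2$ by functions of $x,y$, we thus have $\partial_yz_1=\alpha z_2$ and $\partial_xz_2=\beta z_1$. It follows that $U_{xy}=(\alpha e^{-U})_x-(\beta e^U)_y$, which is (iv).

**Quadratic algebras.** The only condition on the curves is that $\omega$ vanish on $\mathcal A_{m-1}$ and $\mathcal B_{n-1}$. By (b), $d\ge2m-2$, so $n=m$ or $n=m-1$. Both cases occur for every $m$, with any $z\ne0$. For instance, take $a(x)=(1,x,\dots,x^{d-1})$ and $b(y)=a(y)$, and define $\omega$ by $\omega(a(x),a(y))=(x-y)^{2m-3}$.

Suppose that $\chi=0$. Then $\omega$ is degenerate, so $m=n$ and $\mathfrak g$ is a Heisenberg algebra. We define $U$ by
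$$g=\exp(v_2)\exp(Uz)\exp(v_1),\qquad v_1\in\mathcal A_{m-1},\quad v_2\in\mathcal B_{m-1}. \tag{7.3}$$
The function $U_x$ is a polynomial of degree at most two on $\mathfrak g/\mathbb Cz$, and is constant along the hyperplane spanned by $\mathcal A_{m-2}$ and $\mathcal B_{m-1}$. By (4.4), its second derivative along $a^{(m-2)}$ is $-\omega(a^{(m-2)},a^{(m-1)})$. This is nonzero, for otherwise $\omega$ would vanish on $\mathcal A_m$, contrary to (b).

Consequently $U_x=p^2+k_1(x,y)$ and $U_y=q^2+k_2(x,y)$, with independent affine functions $p,q$. Comparing mixed derivatives where $p=q=0$ gives $\partial_yk_1=\partial_xk_2$, so we can remove $k_1$ and $k_2$ by a shift of $U$. Then $pp_y=qq_x$, which implies $p_y=\lambda q$ and $q_x=\lambda p$ for a function $\lambda(x,y)$. Hence $U_{xy}=2\lambda pq$, which is (v).

Suppose that $\chi\ne0$. Choose $h$ with $\chi(h)=1$, and let $E$ be the $\omega$-orthogonal complement of $h$ and $z$. Then $\operatorname{ad}h$ equals $1$ on $E$ and $2$ on $z$. We write $\mathfrak n=E\oplus\mathbb Cz$ and $g=\exp(v+tz)\,s^h$, with $v\in E$. All elements with $\chi=1$ are conjugate under $\exp\mathfrak n$, so there are $c_1(x),c_2(y)\in\exp\mathfrak n$ with
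$$\mathcal A_{m-1}=\operatorname{Ad}_{c_1}(\mathbb Ch\oplus L_1),\qquad \mathcal B_{n-1}=\operatorname{Ad}_{c_2}(\mathbb Ch\oplus L_2).$$
Here $L_1$ and $L_2$ are isotropic osculating spaces of curves in $E$. By (a), $E=L_1\oplus L_2\oplus\mathbb Cv_0$ for some $v_0$. We factorise
$$c_2^{-1}g\,c_1=\exp(v_2)\exp(\psi v_0+Zz)\exp(v_1)\,s^h,\qquad v_i\in L_i. \tag{7.4}$$
Then $\psi$ is a linear form, and $Z-t$ a quadratic form, in $(v,s,1)$. The functions $\psi$ and $Z$ are annihilated by $\mathcal A_{m-1}^L$, while $\psi/s$ and $Z/s^2$ are annihilated by $\mathcal B_{n-1}^R$. Therefore $U=Z/\psi^2$.

To write the equation, put $P=\psi_x/\psi$ and $Q=\psi_y/\psi$. If $P$ were constant on $G$, the hypersurface $\psi=0$ would be independent of $x$ and tangent to every $a(x)^L$, which is impossible. Now $P$ and $Z_x/\psi^2$ are annihilated by $\mathcal A_{m-2}^L$, $\mathcal B_{n-1}^R$ and $z^L$, a distribution of corank one. So $Z_x/\psi^2$ is a function of $P$, and symmetrically $Z_y/\psi^2$ is a function of $Q$.

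The two distributions differ, so $P$ and $Q$ are independent. The function $\psi_{xy}/\psi=P_y+PQ$ is annihilated by $\mathcal A_{m-2}^L$, $\mathcal B_{n-2}^R$ and $z^L$, and hence is a function of $P$ and $Q$. Taking degrees into account,
$$\psi_{xy}=A\psi_x+B\psi_y+C\psi,\qquad Z_x=\psi^2R_1(P),\qquad Z_y=\psi^2R_2(Q), \tag{7.5}$$
where $R_1,R_2$ are polynomials of degree at most two, and all coefficients depend only on $x,y$. We arrive at (vi):
$$\begin{gathered}
u_x=R_1(P)-2uP,\qquad u_y=R_2(Q)-2uQ,\\
u_{xy}=(\partial_yR_1)(P)+\bigl(R_1'(P)-2u\bigr)(AP+BQ+C-PQ)-2Pu_y.
\end{gathered} \tag{7.6}$$
Here and below, the first two relations define $P$ and $Q$.

**The equiaffine algebra.** Now $m=n=3$, and $G$ acts on the plane preserving the area form, which we denote by $\times$. By section 5, $\mathcal A_2$ projects isomorphically onto a Borel subalgebra, and $a$ spans its derived algebra. An element of $\mathcal A_2$ with semisimple nonzero linear part has a unique fixed point $\gamma(x)$. Comparison of its weights shows that $a$ also fixes $\gamma$. Hence $\mathcal A_2$ is the stabiliser of $\gamma$ and of a direction $\tau$, and $a$ is the shear $p\mapsto\bigl(\tau\times(p-\gamma)\bigr)\tau$.

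The condition $a'\in\mathcal A_2$ becomes $\tau\times\gamma'=0$. Since $a$ spans, neither $\gamma$ nor the direction of $\tau$ is constant. Thus $\mathcal A_2$ is the stabiliser of a point of a plane curve together with its tangent line, and the same holds for $\mathcal B_2$ and a plane curve $\bar\gamma(y)$. Such data exist: for $\gamma=(x,x^4)$ the components of $a$ are multiples of $1,x^3,x^4,x^6,x^7$.

Reparametrise so that $\gamma'\times\gamma''=-1$ and $\bar\gamma'\times\bar\gamma''=1$. Writing $\gamma$ for $g\gamma$, put
$$A=(\bar\gamma-\gamma)\times\gamma',\qquad B=(\bar\gamma-\gamma)\times\bar\gamma',\qquad W=\bar\gamma'\times\gamma'.$$
The joint invariant is given by $U^3=AB/W$. One has $A_y=B_x=W$, $(A/W)_x=B/W^2$ and $(B/W)_y=A/W^2$. With $P=A/U^2$ and $Q=B/U^2$, these relations give
$$3u_x=P+P^{-2},\qquad 3u_y=Q+Q^{-2},\qquad 9\,u\,u_{xy}=(P-2P^{-2})(Q-2Q^{-2}). \tag{7.7}$$
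The equation is the same for every choice of the curves.

**The extended Engel algebra.** Again $m=n=3$. Let $G$ act affinely on $\mathbb C^4$, with coordinates $p_0,\dots,p_3$, through the fields
$$\partial_1,\quad\partial_2,\quad\partial_3,\quad T=p_0\partial_1+2p_1\partial_2+3p_2\partial_3,\quad \sum_jj\,p_j\partial_j. \tag{7.8}$$
The last one corresponds to $h$, and $\mathfrak n_1$ is spanned by $T$ and $\partial_1$. The linear parts act on the vectors $(1,t,t^2,t^3)$ by affine changes of $t$.

Any curve of depth two has the form (6.1), and by conjugation we can take for $h$ the standard element. The direction of $c^{-1}c'\in\mathfrak n_1$ must vary, since $a$ spans. After reparametrisation it is that of $T-x\partial_1$, which vanishes at $(x,0,0,0)$. Therefore $\mathcal A_2(x)$ is the stabiliser of $p(x)=c(x)\,(x,0,0,0)$, and $p'=(1,t,t^2,t^3)$ for some $t(x)$. Such curves exist: for $t=x$ and $p_j=x^{j+1}/(j+1)$, the components of $a$ are nonzero multiples of $1,x,\dots,x^4$.

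In the same way $b$ gives a point $\bar p(y)$, with $\bar p_0=-y$. Put $\mu=gp-\bar p$ and $\varrho=x+y$. Then $\mu_0=\varrho$, $\partial_x\mu_j=t^j$ and $\partial_y\mu_j=\bar t^{\,j}$, for functions $t(x)$ and $\bar t(y)$. Define
$$M=\mu_1/\varrho,\qquad Z_2=\mu_2-\varrho M^2,\qquad Z_3=\mu_3-3M\mu_2+2\varrho M^3.$$
The joint invariant is $U=Z_3Z_2^{-3/2}$. With $P=(t-M)Z_2^{-1/2}$ and $Q=(\bar t-M)Z_2^{-1/2}$, we have $\partial_xZ_2=P^2Z_2$ and $P_y=-Q/\varrho-\frac12PQ^2$. Differentiation then gives
$$\begin{gathered}
u_x=P^3-\tfrac32uP^2-\frac{3P}{\varrho},\qquad u_y=Q^3-\tfrac32uQ^2-\frac{3Q}{\varrho},\\
u_{xy}=\tfrac{15}{4}uP^2Q^2+\frac{3uPQ}{\varrho}+\tfrac32(P+Q)\Bigl(\frac2{\varrho^2}+\frac{PQ}{\varrho}-P^2Q^2\Bigr).
\end{gathered} \tag{7.9}$$
This equation is also independent of the curves.

All the algebras allowed by sections 5 and 6 have now been examined. By section 4, every equation constructed from a pair of curves is Darboux integrable with exactly the stated orders. The result announced in section 1 is proved.

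## 8. Conclusions and open questions

We have seen that a Darboux integrable equation with no first order integral is determined by the tails of its linearisation at one generic solution, together with a Lie bracket on them. The bracket must preserve two families of osculating spaces whose dimensions add up to $d-1$. One of these spaces is therefore about half as large as the whole algebra, or larger, and this leaves very few possibilities.

Two consequences can be read from the classification. If one of the orders exceeds three, the group is solvable. If both orders are at least two and they differ by more than one, the equation is linear or of Moutard type.

Our result is local and complex analytic. Different curves in one algebra can give the same equation, as (7.7) and (7.9) illustrate, and we have not removed this redundancy inside the infinite families. Several further problems suggest themselves:

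**(i)** Which are the real forms? Section 4 applies to real analytic equations, so this amounts to sorting the real forms of the algebras and curves found above.

**(ii)** What happens for general second order hyperbolic equations in the plane? There the characteristics depend on the solution, and the manifold $\mathcal P$ has no preferred fibration.

**(iii)** Can systems be treated in the same way? One would need curves of subspaces instead of curves of vectors. The open Toda chains show that simple algebras of every rank then occur, so the argument of section 5 would have to be replaced.
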